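\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=24mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\Cau}{\mathsf C}
\newcommand{\mm}{\mathsf m}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\var}{Var}

\begin{document}

\begin{center}
\large\bf On the Cram\'er--von Mises and Kolmogorov--Smirnov statistics\\ for the spectral distribution of sparse random graphs
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
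\end{center}

\vspace{2ex}
\begin{center}
\begin{minipage}{0.8\textwidth}\footnotesize
Fix $d>0$, let $F_N$ be the empirical spectral distribution of the Erd\H os--R\'enyi graph $G(N,d/N)$, and let $F$ be its limit. We prove that $\sqrt N(F_N-\E F_N)$, with no smoothing, converges to a Gaussian process, both in $L^2$ and at almost every fixed energy. This gives the limiting distribution of the Cram\'er--von Mises statistic centered at $\E F_N$. We also prove that the Kolmogorov--Smirnov distance between $F_N$ and $F$ decays like a power of $N$. In the appendix we show that for every $d>1$ the law $F$ has an absolutely continuous part, whose density is positive almost everywhere.
\end{minipage}
\end{center}

\section{Introduction and main results}

\subsection{Background}
Fix $d>0$. Let $A$ be the adjacency matrix of the graph on $[N]=\{1,\dots,N\}$ in which the edges are present independently with probability $d/N$. We write $\lambda_1,\dots,\lambda_N$ for its eigenvalues and
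\[
F_N(x):=\frac1N\sum_{i=1}^N\mathbf 1(\lambda_i\le x).
\]
The distribution $F_N$ converges weakly in probability to a deterministic law $F$ \cite{KSV,BL}. To describe it, let $\mathbb T$ be a Galton--Watson tree with Poisson$(d)$ offspring, and let $g(z)$ be the diagonal entry of $(A_{\mathbb T}-z)^{-1}$ at the root. Then $\E g$ is the Stieltjes transform of $F$, and
\begin{equation}\label{rde}
g(z)=-\Big(z+\sum_j g_j(z)\Big)^{-1},
\end{equation}
where the $g_j$ correspond to the subtrees of the children of the root. The law $F$ is far from regular. Every eigenvalue of a finite tree is an atom of $F$, so the atoms are dense. Bordenave, Sen and Vir\'ag \cite{BSV} proved that $F$ has a continuous part if and only if $d>1$, leaving its nature open. Arras and Bordenave \cite{AB} found an absolutely continuous part for sufficiently large $d$.

We are interested in the error of the approximation of $F_N$ by a deterministic law. Measured in $L^2$ and in $L^\infty$, this error gives the Cram\'er--von Mises (CvM) and the Kolmogorov--Smirnov (KS) statistics. Bao and He \cite{BH} raised the problem of finding the limiting behaviour of both statistics for the spectrum of a random matrix, and named tests for the parameters of a random graph as one motivation. For Wigner matrices they obtained the limit law of the CvM statistic smoothed on a scale $N^{-\alpha}$, $\alpha<1/3$. The leading order of the KS statistic in the bulk of a Wigner matrix was found in \cite{BLZ}, and a quadratic statistic for the compact classical groups is treated in \cite{Bo}. For random graphs of degree at least $N^\varepsilon$, the fluctuations of the eigenvalue counting function were obtained in \cite{He}. For matrices with independent entries, such results rest on a local semicircle law, which for the Erd\H os--R\'enyi graph is known down to degrees of order $\log N$ \cite{HKM}.

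For fixed $d$ much less is known. Interlacing gives $F_N(x)-\E F_N(x)=O(N^{-1/2})$ in probability \cite{GL}. Central limit theorems for $\tr\varphi(A)$ with differentiable $\varphi$ are due to Shcherbina and Tirozzi \cite{ST} and to Benaych-Georges, Guionnet and Male \cite{BGM}. Fluctuations of the rank of $A$ are accessible by combinatorial methods that are specific to the energy $0$; see \cite{GKSS}. The KS distance between $F_N$ and $F$ tends to zero by the arithmetic argument of L\"uck \cite{Lu,ATV}, but combining that argument with local convergence gives at best a logarithmic rate. For $d>1$ we are not aware of a limit theorem for $F_N(x)$ itself, or of a polynomial bound on the KS distance.

The obstacle is easy to locate. The effect of one vertex on $F_N(x)$ is the sign of a diagonal entry of the Green function at the \emph{real} energy $x$. Where eigenvectors are delocalized, this sign is not determined by any bounded neighbourhood of the vertex. A proof for all $d$ also has to work without knowing which energies are localized.

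\subsection{The statistics and the main results}

\begin{defn}
An energy $x\ne0$ is \emph{regular} if the random variables $\log|g(x+\ii\eta)|$, $0<\eta\le1$, form a tight family. We denote the set of regular energies by $\mathcal R$. A \emph{weight} is either the Lebesgue measure on $\R$ or a finite Borel measure carried by $\mathcal R$. For a weight $\rho$ we set
\[
\mathcal A_N:=\int\big(F_N(x)-\E F_N(x)\big)^2\rho(\dd x),\qquad \mathcal K_N:=\sup_{x\in\R}|F_N(x)-F(x)|.
\]
\end{defn}

The Stieltjes transform of a probability measure has finite nonzero boundary values almost everywhere. By Fubini's theorem, Lebesgue almost every energy is therefore regular. An atom of $F$ is never regular.

\begin{thm}\label{thm:clt}
Let $d>0$ and $X_N:=\sqrt N(F_N-\E F_N)$. The limit $\mathcal C(x,y):=\lim_N\E X_N(x)X_N(y)$ exists for all $x,y\in\mathcal R$, and $\mathcal C(x,x)>0$. Moreover:
\begin{enumerate}
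\item[(i)] The finite-dimensional distributions of $(X_N(x))_{x\in\mathcal R}$ converge to those of the centered Gaussian process with covariance $\mathcal C$.
\item[(ii)] For every weight $\rho$, the process $X_N$ converges in distribution in $L^2(\rho)$ to the centered Gaussian element with covariance kernel $\mathcal C$. In particular,
\[
N\mathcal A_N\overset{d}{\longrightarrow}\sum_{k\ge1}\theta_kZ_k^2,
\]
where the $Z_k$ are independent standard Gaussian variables and the $\theta_k$ are the eigenvalues of the kernel $\mathcal C$ on $L^2(\rho)$.
\end{enumerate}
\end{thm}

The second theorem covers all energies, including the atoms, and compares $F_N$ with $F$ itself.

\begin{thm}\label{thm:ks}
For every $d>0$ there is a constant $C$ such that $\E\mathcal K_N\le CN^{-1/11}$.
\end{thm}

The third theorem shows that the absolutely continuous part of $\dd F$, which is the natural weight in Theorem \ref{thm:clt}, is equivalent to the Lebesgue measure as soon as there is a giant component.

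\begin{thm}\label{thm:ac}
If $d>1$, then $F'(x)>0$ for Lebesgue almost every $x\in\R$. Thus $F$ has a nonzero absolutely continuous part if and only if $d>1$.
\end{thm}

We do not prove that $\E F_N$ can be replaced by $F$ in Theorem \ref{thm:clt}, and we do not obtain a limit law for $\mathcal K_N$; see Section \ref{sec:disc}.

All three proofs regularize the Green function by a complex potential on a few vertices, which we call absorbers. Unlike a complex spectral parameter, $m$ absorbers change the counting function by at most $m$, however singular $F$ may be. As Lloyd observed \cite{Ll}, an absorber has the same average effect as a real potential with a Cauchy distribution. Our main observation is that the graph already contains such potentials. A pendant tree acts as a real potential at its point of attachment, and suitably chosen trees with $L$ vertices imitate a Cauchy variable up to an error $\e^{-\alpha L}$. We show that, once $b-1$ trees have been replaced by Cauchy potentials, replacing the next one changes the averaged Green function by only $1/b$ times this error. The errors are summable, and Theorem \ref{thm:clt} follows. For Theorem \ref{thm:ks} we interpolate between many copies of $G(N,d/N)$ and one large graph, with absorbers that are generated by damped edges between the copies.

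The approximation of real numbers by trees through contracting M\"obius maps follows an idea from the complexity theory of partition functions \cite{BGGS}. Interpolation between system sizes goes back to \cite{GT}, and to \cite{BGT} for sparse graphs. Our absorbers play a role similar to the pinning used for the rank in \cite{CEGHR}. Theorem \ref{thm:ac} relies on Li's theorem on the Fourier decay of stationary measures \cite{Li}.

\subsection{Organization}
Section \ref{sec:pre} collects the tools. In Section \ref{sec:clt} we derive Theorem \ref{thm:clt} from Proposition \ref{pro:key}, which is proved in Section \ref{sec:key}. Section \ref{sec:ks} contains the proof of Theorem \ref{thm:ks}, and Section \ref{sec:disc} discusses what remains open. Theorem \ref{thm:ac} is proved in Appendix \ref{app}.

\subsection{Conventions}
The constants $C,c>0$ may depend on $d$ and on parameters declared fixed, but never on $N$, which we assume to be large. We write $\HH$ for the open upper half-plane and $\widehat\R=\R\cup\{\infty\}$ for its boundary, equipped with the chordal metric. We set $P_i:=e_ie_i^\top$ and $B_{ij}:=e_ie_j^\top+e_je_i^\top$. The matrix $D^{(I)}$ is obtained from $D$ by deleting the rows and columns in $I$.

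\section{Preliminaries}\label{sec:pre}

\subsection{Dissipative matrices and Cauchy potentials}
A complex symmetric matrix $D$ is \emph{dissipative} if $\Im D\ge0$. If it is also invertible, we set
\[
\Theta(D):=\frac1\pi\sum_j\arg\lambda_j(D),\qquad \arg\in[0,\pi].
\]
Then $\pi\Theta$ is a continuous branch of $\arg\det$. For a real symmetric $D$, invertible or not, $\Theta(D)$ denotes the number of negative eigenvalues. Thus $\Theta(x-A)=N(1-F_N(x))$, and $\Theta(z-A)$, $z\in\HH$, is the Poisson integral of this function.

We write $R:=D^{-1}$, $\Sigma_i:=1/R_{ii}$ and $g_i:=-R_{ii}$. If $\Im D\ge\eta>0$, then $\|R\|\le1/\eta$, $\Im\Sigma_i\ge\eta$, and
\begin{equation}\label{schur}
\Theta(D)=\Theta(D^{(I)})+\Theta\big((R_{II})^{-1}\big).
\end{equation}
Indeed, both sides are continuous branches of $\pi^{-1}\arg\det D$ on a convex set, and they agree at $D=\ii$. The last term lies in $[0,|I|]$. By continuity, or by interlacing in the real case, it follows that
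\begin{equation}\label{rank}
|\Theta(D)-\Theta(D')|\le|I|\qquad\text{whenever }D^{(I)}=D'^{(I)}.
\end{equation}
We shall use the Ward identity
\begin{equation}\label{ward}
R^*(\Im D)R=-\Im R,
\end{equation}
and the following formulas for $R^w:=(D+wP_j)^{-1}$:
\begin{equation}\label{rk1}
R^w_{jj}=\frac1{w+\Sigma_j},\qquad R^w_{ij}=\frac{R_{ij}\Sigma_j}{w+\Sigma_j},\qquad R^w_{ii}=R_{ii}-\frac{wR_{ij}^2\Sigma_j}{w+\Sigma_j}.
\end{equation}

For $w\in\HH$, let $\Cau_w$ be the Cauchy law with density $\Im w/(\pi|t-w|^2)$. Let $D$ be dissipative and invertible, and let $w_1,\dots,w_m\in\HH$. Then $D+\sum_bw_bP_{i_b}$ is invertible, since a vector in its kernel vanishes at every $i_b$. If the $v_b$ are independent with laws $\Cau_{w_b}$, then $D+\sum_bv_bP_{i_b}$ is almost surely invertible, and we have Lloyd's formula
\begin{equation}\label{lloyd}
\E f\Big(D+\sum_bv_bP_{i_b}\Big)=f\Big(D+\sum_bw_bP_{i_b}\Big).
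\end{equation}
It holds whenever $f$ is bounded, continuous, and harmonic in each potential, by the Poisson formula applied to one variable at a time. Examples are $f=\Theta$ and $f(D)=((D+wP_i)^{-1})_{ii}$, which is bounded by $1/\Im w$.

\subsection{Linear statistics}
Let $\mathcal F_k$ be the $\sigma$-field generated by the subgraph induced on $[k]$, and let $\E_k:=\E[\,\cdot\,|\mathcal F_k]$. Since $\E_k-\E_{k-1}$ annihilates functions of $A^{(k)}$, for every constant $a$ we have
\begin{equation}\label{mart}
\var\tr\varphi(A)\le\sum_{k=1}^N\E\big|\E_k\big[\tr\varphi(A)-\tr\varphi(A^{(k)})\big]-a\big|^2.
\end{equation}
By interlacing, the increments of the martingale $\E_k\tr\varphi(A)$ are bounded by the total variation of $\varphi$. Hence, as in \cite{GL},
\begin{equation}\label{azuma}
\PP\big(|\tr\varphi(A)-\E\tr\varphi(A)|>t\sqrt N\|\varphi\|_{\rm TV}\big)\le2\e^{-t^2/2}.
\end{equation}
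We quote two known results.

\begin{thm}\label{thm:known}
{\rm(a)} \cite{BL} For fixed $z\in\HH$, the entry $((A-z)^{-1})_{11}$ converges in distribution to $g(z)$.

{\rm(b)} \cite{ST} If $\varphi:\R\to\R$ and its first two derivatives are bounded, then $N^{-1/2}(\tr\varphi(A)-\E\tr\varphi(A))$ converges in distribution to a centered, possibly degenerate, Gaussian variable.
\end{thm}

\subsection{Poisson processes}
Let $\chi$ be a Poisson process with finite intensity $\lambda$, and let $\nabla_b$ denote the change caused by adding the point $b$. Besides the Mecke formula, we use the following standard facts \cite{La}. For square integrable $U$,
\begin{equation}\label{poinc}
\var U\le\E\int(\nabla_bU)^2\lambda(\dd b).
\end{equation}
For bounded real $u_b(\chi)$, the variables $U=\sum_{b\in\chi}u_b(\chi-\delta_b)$ and $\widehat U=\int u_b(\chi)\lambda(\dd b)$ satisfy
\begin{equation}\label{isom}
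\E(U-\widehat U)^2=\E\int u_b^2\,\lambda(\dd b)+\E\iint\nabla_{b'}u_b\,\nabla_bu_{b'}\,\lambda(\dd b)\lambda(\dd b').
\end{equation}

\subsection{Finite trees}
For a finite rooted tree $T$, let $g_T(x)$ be the root entry of $(A_T-x)^{-1}$, viewed as a rational function. If $T$ is attached to the rest of a graph by a single edge from its root to a vertex $i$, then eliminating $T$ from $x-A$ by a Schur complement adds the potential $g_T(x)P_i$. For a finite forest $\mathcal T$ of rooted trees, put
\[
s_{\mathcal T}(x):=x+\sum_{T\in\mathcal T}g_T(x).
\]
Joining the roots of $\mathcal T$ and of one more tree $T$ to a new root produces a tree with value $M_s(g_T(x))$, where $s=s_{\mathcal T}(x)$ and $M_s(u):=-1/(s+u)$.

\begin{lem}\label{lem:dense}
Let $x\ne0$ and $l_0>x^2$. The numbers $s_{\mathcal T}(x)$, where $\mathcal T$ consists of single vertices and of stars with at least $l_0$ leaves, are dense in $\R$.
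\end{lem}

\begin{proof}
A single vertex has the value $-1/x$. A star with $l$ leaves, rooted at its center, has the value $x/(l-x^2)$. This has the opposite sign and tends to $0$ as $l\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:clt}}\label{sec:clt}

Let $\Sigma_k(z):=1/((z-A)^{-1})_{kk}$. This rational function maps $\HH$ to $\HH$ and $\R$ to $\widehat\R$. Our main technical result says that, after averaging over any positive fraction of the vertices, its value on the real axis has nearly the same harmonic averages as its value at a small fixed distance from the axis.

\begin{pro}\label{pro:key}
Fix $\tau>0$, $w\in\HH$ and a continuity point $x\ne0$ of $F$. Then, with $f(u)=1/(w+u)$,
\begin{equation}\label{key}
\lim_{\eta\downarrow0}\limsup_{N\to\infty}\max_{\tau N\le k\le(1-\tau)N}\E\Big|\E_k\big[f(\Sigma_k(x))-f(\Sigma_k(x+\ii\eta))\big]\Big|=0.
\end{equation}
\end{pro}

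\begin{proof}[Proof of Theorem \ref{thm:clt}]
Define $X_{N,\eta}(x):=-N^{-1/2}\big(\Theta(x+\ii\eta-A)-\E\Theta(x+\ii\eta-A)\big)$. We first show that
\begin{equation}\label{approx}
\lim_{\eta\downarrow0}\limsup_{N\to\infty}\E|X_N(x)-X_{N,\eta}(x)|^2=0\qquad\text{for every }x\in\mathcal R.
\end{equation}
The constants and the real and imaginary parts of the functions $1/(w+u)$ span a dense subspace of $C(\widehat\R)$. By the maximum principle, \eqref{key} therefore holds for every $f\in C(\widehat\R)$, extended harmonically to $\HH$.

Let $\xi_k(z):=\Theta(z-A)-\Theta(z-A^{(k)})\in[0,1]$. By \eqref{schur}, $\xi_k(z)=\pi^{-1}\arg\Sigma_k(z)$ on $\HH$. By right continuity, $\xi_k(x)=\mathbf 1(\Sigma_k(x)<0)$ whenever $\Sigma_k(x)\notin\{0,\infty\}$. Choose $h\in C(\widehat\R)$ with $0\le h\le1$, equal to $0$ where $|\log|u||\le Q$ and to $1$ where $|\log|u||\ge Q+1$. Then $f:=(1-h)\mathbf 1_{(-\infty,0)}$ is continuous on $\widehat\R$, and $|\xi_k-f(\Sigma_k)|\le h(\Sigma_k)$ both on $\R$ and on $\HH$. With $z=x+\ii\eta$, the bound \eqref{mart} gives
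\[
\E|X_N(x)-X_{N,\eta}(x)|^2\le\frac1N\sum_k\Big(\E\big|\E_k[f(\Sigma_k(x))-f(\Sigma_k(z))]\big|+\E h(\Sigma_k(x))+\E h(\Sigma_k(z))\Big).
\]
Apply \eqref{key} to $f$ and to $h$, and use Theorem \ref{thm:known}(a). The upper limit in \eqref{approx} is then at most
\[
C\tau+2\sup_{0<\eta\le1}\E h\big(-1/g(x+\ii\eta)\big).
\]
As $Q\to\infty$, the extension of $h$ tends to $0$ uniformly on each set $\{|\log|u||\le Q_0\}$. Since $x$ is regular and $\tau$ is arbitrary, \eqref{approx} follows.

For fixed $\eta$, a linear combination of values of $X_{N,\eta}$ is a smooth linear statistic. It is asymptotically Gaussian by Theorem \ref{thm:known}(b), and its variance converges by \eqref{azuma}. Together with \eqref{approx}, this proves the existence of $\mathcal C$ and assertion (i).

To see that $\mathcal C(x,x)>0$, take $L$ large. The star on $L$ vertices has $1$ or $L-1$ eigenvalues in $(-\infty,x]$. For the path on $L$ vertices this number is $0$ or $L$ if $|x|\ge2$, and it lies in $[2,L-2]$ if $|x|<2$. Condition on the vertex sets of the tree components of size $L$ and on the rest of the graph. These components are then independent uniform labelled trees, and each contributes a fixed positive amount to the conditional variance of $NF_N(x)$. Their expected number is at least $cN$.

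We turn to (ii), first for finite $\rho$. By \eqref{approx}, \eqref{azuma} and Fatou's lemma,
\[
\lim_{\eta\downarrow0}\limsup_{N\to\infty}\E\|X_N-X_{N,\eta}\|^2_{L^2(\rho)}=0.
\]
By \eqref{azuma}, we have $\E X_{N,\eta}(x)^2+\E X'_{N,\eta}(x)^2\le C_\eta$ for all $x$. Since $H^1$ of a bounded interval embeds compactly in the continuous functions, the sequence $(X_{N,\eta})_N$ is tight in $L^2(\rho)$. Hence so is $(X_N)_N$. For $\psi\in L^2(\rho)$, the variable $\int X_{N,\eta}\psi\,\dd\rho$ is a smooth linear statistic. Therefore $\int X_N\psi\,\dd\rho$ is asymptotically Gaussian with variance $\iint\mathcal C(x,y)\psi(x)\psi(y)\rho(\dd x)\rho(\dd y)$. This identifies the limit.

For the Lebesgue measure it remains to control large $|x|$. We have
\[
\int|x|\,|\xi_k(x)-\mathbf 1(x<0)|\,\dd x=\tfrac12\big(\tr A^2-\tr(A^{(k)})^2\big)=\deg k.
\]
By \eqref{mart} we get $\int|x|\,\E X_N(x)^2\dd x\le d$, which suffices. The limit of $N\mathcal A_N=\|X_N\|^2_{L^2(\rho)}$ is obtained by diagonalizing the covariance operator.
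\end{proof}

\section{Proof of Proposition \ref{pro:key}}\label{sec:key}

Throughout this section we fix $\tau$, $w$, and a compact interval $I\subset\R\setminus\{0\}$.

\subsection{Trees that imitate a Cauchy variable}

\begin{lem}\label{lem:trees}
There are $\alpha,C_1,L_0>0$ such that the following holds for all transcendental $x\in I$ and all $L\ge L_0$. The uniform law on labelled trees with $L$ vertices and a given root dominates $\e^{-C_1L}\nu_L$, where $\nu_L$ is a probability measure with
\[
\sup_t\big|\nu_L\big(g_T(x)\le t\big)-\Cau_w((-\infty,t])\big|\le C\e^{-\alpha L}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:dense} and compactness, there is a finite family of forests whose values $s_{\mathcal T}(x)$ meet every subinterval of $[-6,6]$ of length $1/5$, for every $x\in I$. We call these values in $[-6,6]$ admissible. Put $J=[1/5,2/5]$. If $u\in\widehat\R$ and $|u|\ge1/5$, then $u=M_s(u')$ for an admissible $s$ and some $u'\in J$. If $|u|<1/5$, then any admissible $s\in[-1,1]$ gives $u=M_s(u')$ with $|u'|\ge4$. So every $u_0\in\widehat\R$ has an expansion
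\[
u_{j-1}=M_{s_j}(u_j)\quad(j\ge1),\qquad s_j\text{ admissible},\qquad u_j\in J\quad(j\ge2).
\]

We build a tree $T(u_0)$ along a path starting at the root, attaching to the $j$-th vertex of the path the forest with value $s_j$. Each step uses at most $B$ vertices, for a constant $B$. Choose $l_0$ such that stars with at least $l_0$ vertices have $|g_T|\le1/10$ on $I$. We stop when the number of unused vertices lies in $[l_0,l_0+B]$, and we end the path with a star made of these vertices. The tree has exactly $L$ vertices and bounded degrees, and the number of steps is at least $cL$.

The value of the star is within $1/2$ of every point of $J$. If $j\ge3$ and $|u-u_j|\le1/2$, then $|s_j+u_j|\ge5/2$ and $|s_j+u|\ge2$, so
\[
|M_{s_j}(u)-u_{j-1}|\le|u-u_j|/5.
\]
The maps $M_{s_1},M_{s_2}$ are uniformly Lipschitz on $\widehat\R$. Hence the chordal distance from $g_{T(u_0)}(x)$ to $u_0$ is at most $C\e^{-\alpha L}$.

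Let $\nu_L$ be the law of $T(u_0)$, labelled at random, when $u_0$ has law $\Cau_w$. The events $\{g_{T(u_0)}(x)\le t\}$ and $\{u_0\le t\}$ can differ only if $u_0$ is within $C\e^{-\alpha L}$ of $t$ or of $\infty$. This gives the stated bound. Finally, the uniform law gives a rooted isomorphism class $T$ the mass $(L-1)!/(L^{L-2}|{\rm Aut}\,T|)$. This is at least $\e^{-C_1L}$ when the degrees are bounded.
\end{proof}

\subsection{The replacement estimate}
Let $a_1,\dots,a_k$ be complex numbers of modulus at most $1$. For a matrix $D$ whose index set contains $[k]$, put
\[
\Psi(D):=\frac1k\sum_{i=1}^ka_i\big((D+wP_i)^{-1}\big)_{ii},\qquad W_m:=\sum_{b=1}^{m-1}v_bP_{i_b}.
\]
Here the $v_b$ have law $\Cau_w$, the $i_b$ are uniform in $[k]$, and all are independent.

\begin{lem}\label{lem:repl}
Let $D,D'$ be random real symmetric matrices, almost surely invertible and independent of $W_m$. Suppose that $|\E\Theta(D+V)-\E\Theta(D'+V)|\le r$ for every real diagonal matrix $V$. Then
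\[
|\E\Psi(D+W_m)-\E\Psi(D'+W_m)|\le Cr/m.
\]
\end{lem}

\begin{proof}
For $|\zeta|<\Im w$ let
\[
H_D(\zeta):=\E\Theta\Big(D+\sum_{b=1}^m(w+\zeta a_{i_b})P_{i_b}\Big).
\]
This function is harmonic. We differentiate $\log\det$ and use the symmetry in $b$ and \eqref{lloyd} to get
\[
2\pi\ii\,\partial_\zeta H_D(0)=\E\sum_{b=1}^ma_{i_b}\Big(\Big(D+w\sum_{b'=1}^mP_{i_{b'}}\Big)^{-1}\Big)_{i_bi_b}=m\,\E\Psi(D+W_m).
\]
By \eqref{lloyd} and the hypothesis, $|H_D-H_{D'}|\le r$ on the whole disc. The gradient estimate for harmonic functions finishes the proof.
\end{proof}

We use the lemma in two situations. If $D-D'$ is diagonal with at most $l$ nonzero entries, then $r=l$ is allowed by \eqref{rank}. If $D=D_0+uP_j$ and $D'=D_0+u'P_j$, where $u,u'$ are independent of $(D_0,j)$, then we may take for $r$ the Kolmogorov distance between the laws of $u$ and $u'$. Indeed, $t\mapsto\Theta(D_0+V+tP_j)$ is a constant plus the indicator of a half-line.

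\subsection{Proof of Proposition \ref{pro:key}}
Take $I$ with $x$ in its interior, and let $\tau N\le k\le(1-\tau)N$. Put $\Psi_m(z):=\E_k\Psi(z-A+W_m)$. The vertices of $[k]$ are exchangeable, so the expectation in \eqref{key} equals
\[
\E\big[\Psi_1(x)-\Psi_1(x+\ii\eta)\big]
\]
for a suitable $\mathcal F_k$-measurable choice of the $a_i$. All estimates below are uniform in $k$, in the $a_i$, and in the graph induced on $[k]$. The functions $\Psi_m$ are averages of rational functions bounded by $1/\Im w$ on $\HH$. They are therefore holomorphic on $\HH$ and continuous up to $\R$.

\smallskip
\noindent\emph{Step 1: pendant trees.} Let $x'\in I$ be transcendental. Call a connected component of the graph induced on $[N]\setminus[k]$ \emph{pendant} if it is a tree and exactly one edge joins it to $[k]$. The two ends of this edge are its root and its anchor, the anchor being the end in $[k]$. Condition on the vertex sets and roots of the pendant components and on all edges that do not touch them. The compatible graphs all have the same number of edges. Hence the trees are uniform, the anchors are uniform in $[k]$, and all of them are independent.

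By Lemma \ref{lem:trees}, we can mark each pendant component of size $L\ge L_0$ independently with probability $\e^{-C_1L}$, in such a way that a marked component has law $\nu_L$. The number $Y_L$ of marked components of size $L$ is independent of $\mathcal F_k$. With $p=d/N$ and $L_0\le L\le\log N$,
\[
\E Y_L\ge\e^{-C_1L}\binom{N-k}{L}L^{L-1}k\,p^L(1-p)^{LN}\ge N\e^{-C_2L}
\]
for some $C_2\ge\max(1,\alpha)$. Distinct components are disjoint. The probability that two given disjoint sets of size $L$ are both marked components is $(1-p)^{-L^2}$ times the product of the two probabilities. Therefore $\var Y_L\le\E Y_L+CL^2(\E Y_L)^2/N$. By Chebyshev's inequality, with probability $1-o(1)$,
\begin{equation}\label{many}
Y_L\ge\tfrac12N\e^{-C_2L}\qquad\text{for all }L_0\le L\le(\log N)/(2C_2).
\end{equation}

\smallskip
\noindent\emph{Step 2: inserting absorbers.} Fix a small $\varepsilon>0$, and put $m=\lceil\varepsilon N\rceil$ and $l=\lceil\varepsilon^2N\rceil$. On the event \eqref{many}, list the $m-1$ largest marked components by decreasing size, breaking ties by the least vertex. Reveal everything except their trees and anchors. Eliminating them from $x'-A$ does not change $\Psi$, and it leaves the matrix
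\[
D_0+\sum_{b=1}^{m-1}u_bP_{j_b}.
\]
Here $D_0$ is revealed, the $j_b$ are uniform in $[k]$, and all $u_b,j_b$ are independent. Put $\kappa=\alpha/C_2\le1$. By \eqref{many} and Lemma \ref{lem:trees}, the Kolmogorov distance from the law of $u_b$ to $\Cau_w$ is at most
\[
\delta_b:=C(b/N)^\kappa+CN^{-\kappa/2}.
\]
Replace $u_1,u_2,\dots$, in this order, by variables of law $\Cau_w$. All matrices that occur are almost surely invertible, because $x'$ is not an eigenvalue of any graph. At the $b$-th step a copy of $W_b$ is already present, so by Lemma \ref{lem:repl} the step changes $\E\Psi$ by at most $C\delta_b/b$. We arrive at $\E\Psi(D_0+W_m)$ at a total cost of
\[
C\sum_{b<m}\delta_b/b\le C\varepsilon^\kappa+o(1).
\]
The same argument leads from $x'-A+W'_l$, where $W_l'$ is an independent copy of $W_l$, to $D_0+W'_l+W_m$. By Lemma \ref{lem:repl} with $r=l$, the two final expectations differ by at most $Cl/m$. Consequently
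\begin{equation}\label{insert}
|\Psi_1(x')-\Psi_l(x')|\le C\varepsilon^\kappa+o(1).
\end{equation}
By continuity this holds for all $x'\in I$. By the Poisson formula it also holds at $x+\ii\eta$, with an additional error $C\eta$.

\smallskip
\noindent\emph{Step 3: leaving the real axis.} Let $Q$ be the $N\times l$ matrix with columns $e_{i_1},\dots,e_{i_l}$, and let $\Gamma(z):=Q^\top(z-A)^{-1}Q$. By \eqref{lloyd} and symmetry, for $z\in\HH$,
\[
\Psi_l(z)=\frac1l\,\E_k\sum_{b=1}^la_{i_b}S_{bb}(z),\qquad S(z):=Q^\top(z-A+wQQ^\top)^{-1}Q=\frac1w-\frac1{w^2}\Big(\Gamma(z)+\frac1w\Big)^{-1}.
\]
The last inverse has norm at most $C$ for any matrix $\Gamma$ with $\Im\Gamma\le0$. Let $\mathcal N_\sigma$ be the number of eigenvalues of $A$ in $[x-\sigma,x+\sigma]$. Split $\Gamma=\Gamma_1+\Gamma_2$, where $\Gamma_1$ is the contribution of these eigenvalues. Both parts have nonpositive imaginary part. Let $z=x+\ii\eta$ and $z'=x+\ii\eta'$ with $0<\eta'<\eta$. Then $\Gamma_1(z)-\Gamma_1(z')$ has rank at most $\mathcal N_\sigma$, and $\Gamma_2(z)-\Gamma_2(z')$ has trace norm at most $l\eta/\sigma^2$. Changing one part at a time, we find that $S(z)-S(z')$ has trace norm at most $C(\mathcal N_\sigma+l\eta/\sigma^2)$. Let $\eta'\downarrow0$ and use \eqref{insert}:
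\[
\E|\Psi_1(x)-\Psi_1(x+\ii\eta)|\le C\Big(\varepsilon^\kappa+\eta+\frac\eta{\sigma^2}+\frac{\E\mathcal N_\sigma}{\varepsilon^2N}\Big)+o(1).
\]
We let $N\to\infty$, $\eta\to0$, $\sigma\to0$ and $\varepsilon\to0$, in this order. Since $F$ is continuous at $x$, the proposition follows. \qed

\section{Proof of Theorem \ref{thm:ks}}\label{sec:ks}

In this section we set
\[
n:=\lceil N^{1/11}\rceil,\qquad m:=N/n,\qquad\eta:=\e^{-n^2}.
\]
The main estimate compares $\E F_N$ with $F$ on the exponentially small scale $\eta$.

\begin{pro}\label{pro:smooth}
For $z=x+\ii\eta$ with $|x|\le2N$,
\[
\Big|\frac1N\E\Theta(z-A)-\frac1\pi\int\arg(z-t)\,\dd F(t)\Big|\le\frac Cn.
\]
\end{pro}

\begin{proof}[Proof of Theorem \ref{thm:ks}]
We remove the smoothing by a variant of L\"uck's argument \cite{Lu}. Let $A'$ be an independent copy of the model, of size $N'$. The product of the nonzero eigenvalues $\lambda_i-\lambda_j'$ of the integer matrix $A\otimes1-1\otimes A'$ is a nonzero integer. Hence, for $0<s<1$,
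\[
\#\{(i,j):0<|\lambda_i-\lambda'_j|<s\}\,\log(1/s)\le\sum_{i,j}|\lambda_i-\lambda'_j|.
\]
The right side has mean at most $2\sqrt d\,NN'$. Let neither, one, or both of the sizes tend to infinity. For $\sigma=\sqrt\eta$ and $\beta:=\dd\,\E F_N+\dd F$, we obtain
\[
(\beta\otimes\beta)\{(t,t'):0<|t-t'|<5\sigma\}\le C/n^2.
\]
Let $|x|\le N$ and $J=[x-2\sigma,x+2\sigma]$, and let $a$ be a point of $J$ of largest $\beta$-mass. The left side is at least $\beta(J)\beta(J\setminus\{a\})$, so $\beta(J\setminus\{a\})\le C/n$. If $a\le x$, then $\beta((x,x+2\sigma])\le C/n$. In this case the Poisson integrals of $\E F_N$ and $F$ at $x+\sigma+\ii\eta$ are within $C/n$ of $\E F_N(x)$ and $F(x)$. If $a>x$, the same is true at $x-\sigma+\ii\eta$. Proposition \ref{pro:smooth} now gives $|\E F_N(x)-F(x)|\le C/n$. For $|x|>N$ this bound follows from Chebyshev's inequality.

Finally, apply \eqref{azuma} to $F_N$ and to its left limits at the $N$-quantiles of $\E F_N$. By monotonicity, $\E\sup_x|F_N-\E F_N|\le C\sqrt{\log N/N}$.
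\end{proof}

The rest of the section proves Proposition \ref{pro:smooth}.

\subsection{Interpolation}
Take $K$ blocks of $N$ vertices and $s\in[0,1]$. The letter $y$ denotes independent marks, with $\log y$ uniform on $[-3n^2,3n^2]$; thus $\eta^3\le y\le\eta^{-3}$. We form a matrix $D$ by adding to $z$ the following terms, which come from independent Poisson processes:
\begin{itemize}
\item $-B_{ij}$, at rate $(1-s)d/(2N)$ for each ordered pair $(i,j)$ in a common block;
\item $-B_{ij}$, at rate $sd/(2KN)$ for each ordered pair;
\item $-B_{ij}+\ii yP_i$, at rate $1/(nKN)$ for each ordered pair;
\item $\ii yP_i$, at rate $1/n$ for each vertex.
\end{itemize}
Let $\Lambda_K(s):=\E\Theta(D)/(KN)$. By \eqref{rank}, the last two kinds of terms change $\Lambda_K$ by $O(1/n)$. A Poisson multigraph can be coupled with the corresponding Erd\H os--R\'enyi graph so that they differ in $O(1)$ edges on average. Hence $\Lambda_K(0)$ is within $C/n$ of the first term in Proposition \ref{pro:smooth}, and for large $K$ the value $\Lambda_K(1)$ is within $C/n$ of the second.

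Put $\Delta_{ij}:=\Theta(D-B_{ij})-\Theta(D)\in[-2,2]$. Differentiating the Poisson weights gives
\[
\Lambda_K'(s)=\tfrac d2\,(\E\Delta_{ij'}-\E\Delta_{ij}),
\]
where $i,j$ are uniform in the first block and $j'$ is uniform among all vertices. By Fatou's lemma it suffices to show that, for fixed $N$ and $s$, every limit point of $\Lambda_K'(s)$ as $K\to\infty$ is $O(1/n)$.

By \eqref{schur}, for $i\neq j$ the quantity $\Delta_{ij}$ is a continuous function of the block $R_{II}$, $I=\{i,j\}$, on the convex set $\{\Im R_{II}<0\}$. It is a branch of
\begin{equation}\label{edge}
\frac1\pi\arg\big((1-R_{ij})^2-R_{ii}R_{jj}\big),
\end{equation}
and at $R_{ij}=0$ it takes the value
\[
\Delta^0_{ij}:=\frac1\pi\big(\arg(\Sigma_j+g_i)-\arg\Sigma_j\big).
\]

Pass to a subsequence along which the law of $g_{j'}$ converges to some $\mu$. Let $R'$ be the inverse of the matrix obtained by deleting the first block and all Poisson points that touch it. It is independent of these points, whose outer ends are independent and uniform. We make three observations as $K\to\infty$.
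\begin{itemize}
\item By \eqref{ward}, the entry of $R'$ at a uniform pair of vertices tends to $0$ in probability. So does $R_{ij'}$.
\item A perturbation of rank $r$ changes the inverse by at most $2r/\eta$ in trace norm. Hence $R_{j'j'}-R'_{j'j'}\to0$ in probability.
\item By the same bound and \eqref{poinc}, the empirical law of the diagonal entries of $-R'$ converges to $\mu$ in probability.
\end{itemize}
So the restriction of $-R'$ to the outer ends and to $j'$ converges to a diagonal matrix with independent entries of law $\mu$. It follows that the Schur complement of $D$ on the first block converges in law to an $N\times N$ matrix $\mathcal D$. This matrix is the sum of $z$, of the terms of the first kind, and of independent Poisson potentials at each vertex, of the forms
\[
g\ \ (\text{rate }sd),\qquad -(\ii y-1/g)^{-1}\ \ (\text{rate }1/n),\qquad g+\ii y\ \ (\text{rate }1/n),\qquad \ii y\ \ (\text{rate }1/n),
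\]
where $g$ has law $\mu$. Moreover, $g_{j'}$ is asymptotically independent of $\mathcal D$. By symmetry between the blocks, $-(\mathcal D^{-1})_{ii}$ has law $\mu$. In particular $\mu(\HH)=1$.

From now on $R,\Sigma_j,g_j,\Delta_{ij}$ refer to $\mathcal D$, and $i,j$ are independent and uniform in $[N]$ unless they are summed over. Define
\[
\mm:=\int\Cau_g\,\mu(\dd g),\qquad\widehat\mm:=\frac1N\sum_i\Cau_{g_i},\qquad\mathsf p:=\frac1N\sum_j\Cau_{-\overline{\Sigma}_j},\qquad\Pi(t):=\mathsf p((t,\infty))=\frac1{\pi N}\sum_j\arg(\Sigma_j+t).
\]
Then $\E\widehat\mm=\mm$, and the limit point of $\Lambda'_K(s)$ is $-d\mathcal E/2$, where
\begin{equation}\label{calE}
\mathcal E:=\E\Delta_{ij}-\int\E\big(\Pi(t)-\Pi(0)\big)\mm(\dd t)=\E(\Delta_{ij}-\Delta^0_{ij})+\E\int(\Pi-\E\Pi)\,\dd\widehat\mm.
\end{equation}
By \eqref{lloyd}, replacing each potential $g+\ii y$ by $t+\ii y$, with $t$ of law $\Cau_g$, changes none of $\E\Delta_{ij}$, $\E\Pi$, $\E\widehat\mm$. We make this replacement. Both $\E\widehat\mm=\mm$ and \eqref{calE} remain valid, with the same value of $\mathcal E$.

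We call the potentials $t+\ii y$ and $\ii y$ the absorbers. They form a Poisson process of points $b=(j,t,y)$ with intensity $\lambda_1+\lambda_0$. Both measures have mass $m$ and make $j$ uniform. Under $\lambda_1$ the variable $t$ has law $\mm$, and under $\lambda_0$ it is $0$.

\subsection{Concentration}
The measure $\mm$ has a density. Divide $\R$ into consecutive intervals $J_1,\dots,J_n$ of $\mm$-mass $1/n$, and put
\[
\Pi_a:=n\int_{J_a}\Pi\,\dd\mm,\qquad\mathcal X:=\max_a|\Pi_a-\E\Pi_a|.
\]
Let $\mathbf a_j$ be the off-diagonal part of the $j$-th column of $\mathcal D$, so that $\E\|\mathbf a_j\|^2\le C$. The vertex $j$ carries an absorber with probability at most $2/n$. The other potentials have modulus at most $1/\eta$, and $|\Sigma_j|\le|\mathcal D_{jj}|+\|\mathbf a_j\|^2/\eta$. By Markov's inequality,
\begin{equation}\label{big}
\PP(|\Sigma_j|>\eta^{-2})\le C/n.
\end{equation}

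\begin{lem}\label{lem:conc}
We have $\E\mathcal X\le C/n$.
\end{lem}

\begin{proof}
For $b=(j,t,y)$ let
\[
u_b:=\Re\frac y{\Sigma_j+t+\ii y}=y\,\partial_y\arg(\Sigma_j+t+\ii y)\in[-1,1],\qquad\widehat U_a:=\int\mathbf 1(t\in J_a)\,u_b\,\lambda_1(\dd b).
\]
Integrate in $y$. At $y=\eta^3$ the argument is $\arg(\Sigma_j+t)+O(\eta)$. At $y=\eta^{-3}$ it is $\arg(t+\ii\eta^{-3})+O(\eta)$, provided that $|\Sigma_j|\le\eta^{-2}$. Thus, with deterministic $c_a$,
\begin{equation}\label{PiU}
\Pi_a=c_a-\frac{6n^3}{\pi m}\widehat U_a+O\Big(\eta+\frac1N\#\{j:|\Sigma_j|>\eta^{-2}\}\Big).
\end{equation}

Consider the matrix $S_{bb'}:=\sqrt{y_by_{b'}}\,R_{j_bj_{b'}}$, indexed by the absorbers. By \eqref{ward}, $S^*S\le-\Im S$, so $\|S\|\le1$. Let $U_a$ be the sum of $\Re S_{bb}$ over the points of the $\lambda_1$-process with $t_b\in J_a$. Adding any one Poisson point to $\mathcal D$ changes the existing entries of $S$ by a matrix of rank at most $2$ and norm at most $2$. It also creates at most one new diagonal entry. Hence $\sum_a|\nabla U_a|\le5$, and \eqref{poinc} gives
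\begin{equation}\label{varU}
\sum_a\var U_a\le CN.
\end{equation}
By \eqref{rk1}, the pair $U_a,\widehat U_a$ is of the form in \eqref{isom}. Therefore
\begin{equation}\label{UU}
\sum_a\E(U_a-\widehat U_a)^2\le m+2\,\E\iint|\nabla_{b'}u_b|\,\lambda_1(\dd b)\lambda_1(\dd b').
\end{equation}

Let $b=(j,t,y)$ and $b'=(i,t',y')$. The pairs with $i=j$ contribute at most $Cm^2/N$. For $i\ne j$, let $R[w']$ be the inverse of $\mathcal D+(t+\ii y)P_j+w'P_i$. Then $u_b=\Re\,yR[0]_{jj}$, and $\partial_{w'}R[w']_{jj}=-R[w']_{ij}^2$. Move $w'$ vertically from $0$ to $\infty$, and then vertically down to $t'+\ii y'$. This gives
\[
|\nabla_{b'}u_b|\le\int_0^\infty y\big(|R[\ii v]_{ij}|^2+|R[t'+\ii v]_{ij}|^2\big)\,\dd v.
\]
By \eqref{ward}, the integrand is at most $2/\eta$. By \eqref{ward} for the minor without $i$, it is also at most $2\|\mathbf a_i\|^2/(\eta v^2)$. So the range $v\notin[\eta^3,\eta^{-3}]$ contributes at most $Cm^2\eta^2$ to \eqref{UU}. In the remaining range, $\dd v$ is $6n^2v$ times the law of a mark. By the Mecke formula, this range contributes at most
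\[
Cn^2\,\E\sum_{b,b'}|S_{bb'}|^2\le Cn^2m.
\]
Together with \eqref{varU}, we obtain $\sum_a\var\widehat U_a\le C(N+n^2m)\le CnN$. By \eqref{big} and \eqref{PiU},
\[
\E\mathcal X\le C\frac{n^3}m\sqrt{nN}+\frac Cn=C\frac{n^{9/2}}{\sqrt N}+\frac Cn\le\frac Cn.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{pro:smooth}}
It remains to show that $|\mathcal E|\le C/n$. Set $\Pi_a=1$ for $a\le0$ and $\Pi_a=0$ for $a>n$, and let $J_a=\emptyset$ for these $a$. The numbers $q_a:=\E(\Pi_{a-2}-\Pi_{a+2})$ are nonnegative and have sum at most $4$. Since $\Pi$ is decreasing,
\[
\sup_{J_a}|\Pi-\E\Pi|\le\mathcal X+q_a,\qquad\mathsf p(J_{a-1}\cup J_a\cup J_{a+1})\le2\mathcal X+q_a.
\]
We have $\E\widehat\mm(J_a)=1/n$. By Lemma \ref{lem:conc}, the last term of \eqref{calE} is therefore $O(1/n)$, and
\begin{equation}\label{close}
\E\sum_a\widehat\mm(J_a)\,\mathsf p(J_{a-1}\cup J_a\cup J_{a+1})\le C/n.
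\end{equation}

To estimate $\Delta_{ij}-\Delta^0_{ij}$ for $i\ne j$, put
\[
r:=|g_i+\Sigma_j|,\qquad r':=\min(r,|\Sigma_j|)\ge\eta,\qquad\omega:=\frac{|R_{ij}\Sigma_j|^2}{r'\,\Im g_i}.
\]
We have $|1-R_{ii}R_{jj}|=r/|\Sigma_j|$ and $\Im g_i\le r$. Hence
\[
\frac{|R_{ij}|}{|1-R_{ii}R_{jj}|}\le\sqrt\omega,\qquad\frac{|R_{ij}|^2}{|1-R_{ii}R_{jj}|}\le\omega.
\]
Moving $R_{ij}$ linearly to $0$ in \eqref{edge}, we get
\begin{equation}\label{off}
|\Delta_{ij}-\Delta^0_{ij}|\le C\min(1,\sqrt\omega).
\end{equation}

Let $J$ be the interval with center $-\Re\Sigma_j$ and half-length $2r$. Both $\Cau_{g_i}$ and $\Cau_{-\overline\Sigma_j}$ give it mass at least $1/2$. If $\mm(J)<1/n$, then $J$ meets at most two consecutive intervals $J_a$. By \eqref{close}, this has probability at most $C/n$. In view of \eqref{big}, the event
\[
\Omega:=\{i\ne j,\ \mm(J)\ge1/n,\ |\Sigma_j|\le\eta^{-2}\}
\]
has probability at least $1-C/n$.

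On $\Omega$, consider an additional absorber $w=t+\ii y$ at $j$ with $r'\le y\le\e r'$. We take $t\in J$ if $r\le|\Sigma_j|$, and $t=0$ otherwise. The rate of such absorbers at $j$ is at least $1/(6n^4)$. They satisfy $r'\le|w+\Sigma_j|\le6r'$ and $|w|\le7|\Sigma_j|$. By \eqref{rk1},
\[
y|R^w_{ij}|^2\ge\frac\omega{36}\Im g_i,\qquad|\Im R^w_{ii}|\le(1+7\omega)\Im g_i.
\]
On the other hand, \eqref{ward} gives $\sum_by_b|R_{ij_b}|^2\le|\Im R_{ii}|$, where the sum runs over the absorbers of $\mathcal D$. By the Mecke formula,
\[
1\ge\E\sum_b\frac{y_b|R_{ij_b}|^2}{|\Im R_{ii}|}\ge\frac{cN}{n^4}\,\E\big[\min(1,\omega)\mathbf 1_\Omega\big].
\]
With \eqref{off} we obtain $\E|\Delta_{ij}-\Delta^0_{ij}|\le C/n+Cn^2/\sqrt N\le C/n$. Thus $|\mathcal E|\le C/n$. \qed

\section{Further discussion}\label{sec:disc}

\noindent$\bullet$ \emph{The centering.}
For a simple null hypothesis, $\E F_N$ can be simulated. For two independent graphs no centering is needed: by Theorem \ref{thm:clt}, $\frac N2\int(F_N-\widetilde F_N)^2\dd\rho$ has the same limit as $N\mathcal A_N$. Centering at $F$ would require a bound $o(N^{-1/2})$ on $\E F_N-F$, which is well beyond Theorem \ref{thm:ks}. We expect the following.

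\begin{con}
For every $d>0$ and almost every $x$, we have $\sqrt N(\E F_N(x)-F(x))\to0$.
\end{con}

\noindent$\bullet$ \emph{Atoms and the KS statistic.}
Theorems \ref{thm:clt} and \ref{thm:ks} place $\E\mathcal K_N$ between $cN^{-1/2}$ and $CN^{-1/11}$. A limit law for $\mathcal K_N$ would also have to describe the fluctuations at the atoms of $F$. There $\Sigma_k(x)$ equals $0$ or $\infty$ with positive probability, so continuous functions of $\Sigma_k(x)$ no longer determine $\xi_k(x)$. The energy $0$ is exceptional for a second reason, since Lemma \ref{lem:dense} fails there.

\smallskip
\noindent$\bullet$ \emph{The spectral type of $F$.}
Theorem \ref{thm:ac} concerns the averaged spectral measure, and it says nothing about the spectral type of a single Galton--Watson tree. We do not know whether $F$ has a singular continuous part.

\appendix
\section{The absolutely continuous part of $F$}\label{app}

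We use the following case of a theorem of Li. The group $SL_2(\R)$ acts on $\widehat\R$ by M\"obius maps.

\begin{thm}[\cite{Li}]\label{thm:li}
Let $M$ be a random element of $SL_2(\R)$ with $\E\|M\|^\varepsilon<\infty$ for some $\varepsilon>0$, whose support generates a Zariski dense subgroup. Let $\nu$ be a probability measure on $\widehat\R$ that is stationary under $M$. Then for every $\psi\in C_c^\infty(\R)$ there are $C,\delta>0$ such that
\[
\Big|\int\e^{\ii\xi t}\psi(t)\,\nu(\dd t)\Big|\le C(1+|\xi|)^{-\delta}\qquad(\xi\in\R).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
For $d\le1$ the tree $\mathbb T$ is almost surely finite, and $F$ is purely atomic. Let $d>1$ and $\Sigma(z):=-1/g(z)$. We place an absorber $\ii y$ at the root. The function $-1/(\Sigma(z)+\ii y)$ is the Stieltjes transform of a probability measure. This measure has a density, because the function is bounded by $1/y$. As $y\downarrow0$, it converges weakly to the spectral measure of the root. Take expectations, integrate against a nonnegative continuous function, and apply Fatou's lemma. This gives
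\begin{equation}\label{fatou}
\pi F'(x)\ge\liminf_{y\downarrow0}\E\frac{y+\Im\Sigma(x+\ii0)}{|\Sigma(x+\ii0)+\ii y|^2}\qquad\text{for almost every }x.
\end{equation}

By the weak $L^1$ bound for Stieltjes transforms, $\int_I|g(x+\ii0)|^{1/2}\dd x\le C_I$ for every bounded interval $I$. So for almost every $x\neq0$, the limit $g:=g(x+\ii0)$ exists almost surely, is finite and nonzero, and satisfies $\E|g|^{1/2}<\infty$. Fix such an $x$ for which \eqref{fatou} holds, and write $\Sigma=-1/g$. If $\Im\Sigma>0$ with positive probability, the right side of \eqref{fatou} is positive by Fatou's lemma. We may therefore assume that $g$ is almost surely real.

Let $\nu$ be the law of $g$ conditioned on $\mathbb T$ being infinite. Under this conditioning, the number of children of the root with an infinite subtree is a Poisson variable conditioned to be positive. Their values are independent with law $\nu$. The other children carry an independent Poisson forest of finite trees, and every finite forest has positive probability. Single out the first infinite child, with value $g_1$. By \eqref{rde}, $g=M_s(g_1)$, where $s$ is the sum of $x$ and the values of the other children, and $s$ is independent of $g_1$. Hence $\nu$ is stationary under
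\[
M_s=\begin{pmatrix}0&-1\\1&s\end{pmatrix}.
\]
We have $\E|s|^{1/2}<\infty$. The law of $s$ has full support, by Lemma \ref{lem:dense} applied on the event that there is only one infinite child. The matrices $M_s$, $s\in\R$, generate $SL_2(\R)$, so Theorem \ref{thm:li} applies.

Choose $\psi\in C_c^\infty(\R)$ with $0\le\psi\le1$ and $\int\psi\,\dd\nu>0$. For large $l$, the convolution power $(\psi\nu)^{*l}$ has an integrable Fourier transform, and hence a continuous density. Thus $\nu^{*l}$ dominates a positive multiple of the Lebesgue measure on some open interval $J$. By Lemma \ref{lem:dense}, there is a finite forest $\mathcal T$ with $-s_{\mathcal T}(x)\in J$. With positive probability, the root has exactly $l$ infinite children and its finite children carry exactly $\mathcal T$. On this event $\Sigma=s_{\mathcal T}(x)+g_1+\dots+g_l$. Therefore $\PP(|\Sigma|\le y)\ge c(x)y$ for all small $y$, with $c(x)>0$. It follows that
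\[
\E\frac y{\Sigma^2+y^2}\ge\frac{\PP(|\Sigma|\le y)}{2y}\ge\frac{c(x)}2,
\]
and \eqref{fatou} gives $F'(x)>0$.
\end{proof}

\end{document}
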